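# The Triangle Condition below Six Dimensions for Poisson Stick Percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the union of a Poisson process of sticks in $\mathbb R^d$ with unit radius, uniform directions, and lengths of tail exponent $a$. For $d\ge3$ and $2<a<2+d/3$ we prove an infrared bound and the triangle condition, with no small parameter. The phase transition is sharp and continuous, $\gamma=1$, and $\delta=\min\{2,a-1\}$ if $a\ne3$. For $3<a<10/3$ the triangle condition holds if and only if $d\ge4$. A strongly correlated model that connects only by contact can therefore have an upper critical dimension below six, which answers a question of Dickson and Heydenreich. The proof uses no lace expansion. It combines the abundance of long sticks with projection estimates for clusters.

## 1 Introduction

### 1.1 Phase transition and dimension

Above its upper critical dimension, a percolation model should have the critical exponents of a branching process. For Bernoulli percolation this dimension is expected to be six. The standard route to mean-field behaviour is the triangle condition of Aizenman and Newman [AN84]. It is known for $d\ge11$, and for sufficiently spread-out models with $d>6$ [HS90, FH17, DMPS26].

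Dickson and Heydenreich [DH22], building on [HHLM19], proved it for marked random connection models in sufficiently high dimension. They assume that the expected degree is bounded uniformly over pairs of marks. They also asked whether strong correlations can move the upper critical dimension of a short-range model away from six.

The example they discuss, the Gaussian free field on the cable system, does not do so. It is mean-field for $d>6$ [Wer21, CD25] and has different exponents for $d=3$ [DPR23]. By [Lup16], its clusters are those of a Poisson soup of loops of unbounded size, joined on contact. We replace the loops by straight sticks and show that the answer is **yes**: mean-field exponents then occur in dimensions four and five.

### 1.2 Earlier work

Stick percolation is studied in [Roy91, Bro21], and heavy-tailed convex grains in [TU17, GKM24]. These papers concern the existence and location of the phase transition. To our knowledge, critical exponents have not been determined for such models below dimension six.

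The closest results concern long-range Bernoulli percolation, in which independent edges jump a distance $|x|$ at rate $|x|^{-d-\alpha}$. For $\alpha<2$ and $d>3\alpha$, mean-field behaviour was proved for spread-out kernels in [HHS08], and without a small parameter by Hutchcroft [Hut25].

We borrow three ideas from Hutchcroft:

- truncating the range at the critical intensity [Hut25];
- showing that an excess of connectivity at one scale grows at the next [Hut22a];
- splitting a large cluster into disjoint pieces [Hut21].

We also use the tree-graph and triangle arguments of [AN84], the relative entropy method of [DM23, Hut22b], and the finite-set criterion of [DT16] as applied in [BB24]. Lemma 3.4 is a discrete form of the Frostman and Marstrand arguments [Mat95].

### 1.3 The stick model

Let $d\ge2$ and $a>2$, and set $\alpha:=a-2$.

**Assumption L.** The function $\varrho$ is a probability density on $[1,\infty)$, and $\ell^{a+1}\varrho(\ell)$ is bounded above and below by positive constants.

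The *stick* $S(x,e,\ell)$ is the set of points within distance $1$ of the segment $[x,x+\ell e]$. Let $\nu(\mathrm dS)=\mathrm dx\,\mathrm de\,\varrho(\ell)\,\mathrm d\ell$, with $\mathrm de$ the uniform probability on the unit sphere. Let $\omega$ be a Poisson process with intensity $\lambda\nu$. Its *clusters* are the connected components of the union of its sticks.

We write $A\leftrightarrow A'$ if the sets $A,A'$ intersect or meet a common cluster. We put $\mathscr C(A)=\{x:x\leftrightarrow A\}$, write $|\cdot|$ for volume and $B_u=B(0,u)$ for a ball, and define
$$\tau_\lambda(x)=\mathbb P_\lambda(0\leftrightarrow x),\qquad \chi(\lambda)=\mathbb E_\lambda|\mathscr C(0)|=\int\tau_\lambda,\qquad \theta(\lambda)=\mathbb P_\lambda(|\mathscr C(0)|=\infty).$$
Let $\lambda_c=\inf\{\lambda:\theta(\lambda)>0\}$. It is finite because sticks contain unit balls. It is positive by a branching bound, since the expected number of sticks meeting a given one involves only the product of the lengths and $\int\ell^2\varrho<\infty$. With $\star$ denoting convolution, the triangle diagram is
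$$\triangle_\lambda=\lambda^2\sup_x\,(\tau_\lambda\star\tau_\lambda\star\tau_\lambda)(x).$$

This is a marked random connection model with marks $(e,\ell)$ and unbounded degrees. It is short-range in the same sense as the loop soup: connections are continuous paths in a random set. For $a<d$ its correlations are strong, since of order $u^{d-a}$ individual sticks cross the annulus $B_{2u}\setminus B_u$.

### 1.4 Overview

A stick of length $\ell$ joins about $\ell^2$ pairs of unit balls. This suggests a comparison with long-range percolation of index $\alpha$, but there are two obstacles. First, a stick can meet one cluster many times, so the volume of a cluster need not determine how likely it is to be hit. Second, the branches attached to a long stick all share that stick, so clusters do not split into independent pieces.

Section 2 states the results and Section 3 collects tools. In Section 4 we use that a few long sticks can be added almost without changing the law. This gives polynomial decay of critical connection probabilities. Section 5 uses this decay to overcome both obstacles, up to logarithms. Section 6 obtains the exponent $\alpha$ for the two-point function. Section 7 determines the susceptibility, and Section 8 completes the proofs. The geometric and Fourier lemmas are proved in Appendix A.

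## 2 Results

The symbols $\lesssim$ and $\asymp$ hide constants that depend only on $d$, $\varrho$ and fixed auxiliary exponents.

### 2.1 Two-Point Function

**Theorem 2.1.** *Let $d\ge3$ and $2<a<2+d/3$. Then*
$$\int_{B_u}\tau_{\lambda_c}\lesssim u^\alpha\quad(u\ge1),\qquad 0\le\widehat\tau_\lambda(k)\lesssim\max\{1,|k|^{-\alpha}\}\quad(\lambda<\lambda_c),$$
*and $\triangle_{\lambda_c}<\infty$.*

**Proposition 2.2.** *Let $d\ge2$, $a>2$ and $a\ne3$. Then $\int_{B_u}\tau_{\lambda_c}\gtrsim u^{\min\{\alpha,1\}}$ for $u\ge1$. If $a>3$ and $d\le3$, then $\triangle_{\lambda_c}=\infty$.*

### 2.2 Critical Exponents

**Theorem 2.3.** *Let $d\ge3$ and $2<a<2+d/3$. Then $\theta(\lambda_c)=0$ and*
$$\chi(\lambda)\asymp(\lambda_c-\lambda)^{-1}\qquad(\lambda_c/2\le\lambda<\lambda_c).$$
*If $a\ne3$ and $\delta:=\min\{2,a-1\}$, then*
$$\mathbb P_{\lambda_c}(|\mathscr C(0)|\ge n)\asymp n^{-1/\delta}\quad(n\ge1),\qquad \theta(\lambda)\lesssim(\lambda-\lambda_c)^{1/(\delta-1)}\quad(\lambda>\lambda_c).$$

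The following is immediate from these three statements.

**Corollary 2.4.**

1. *For $3<a<10/3$, the triangle condition holds if and only if $d\ge4$. In all these dimensions $\gamma=1$ and $\delta=2$.*
2. *For $d=3$ and $2<a<3$, we have $\gamma=1$, $\delta=a-1$ and $\int_{B_u}\tau_{\lambda_c}\asymp u^{a-2}$.*

**Remark 2.5.** The value $\delta=a-1$ is the one predicted for non-spatial graphs with the same degree tail [CBH02]. We do not prove a matching lower bound on $\theta$. For $3<a<4$ we expect the upper critical dimension to be exactly $3(a-2)$, but we prove failure of the triangle condition only for $d\le3$.

## 3 Preliminaries

### 3.1 Probabilistic Lemmas

We write $\mathbb P_{\lambda,t}$, $\tau_{\lambda,t}$ and $\chi(\lambda,t)$ for the model that keeps only sticks of length at most $t\in[2,\infty]$. Unless stated otherwise, $\lambda\in[\lambda_c/2,2\lambda_c]$, and all estimates are uniform in $\lambda$ and $t$. Lemmas 3.1 and 3.2 hold equally for any length intensity between those of $(\lambda_c/2,2)$ and $(2\lambda_c,\infty)$.

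We use the Mecke equation, the FKG inequality and the Margulis–Russo formula [LP18]. We also use the BK inequality [vdB96]: the probability that increasing events are witnessed by disjoint finite families of sticks is at most the product of their probabilities.

Ziesche [Zie18] proved that in a subcritical Boolean model with compact grains of bounded diameter, cluster volumes have exponential tails. Hence
$$\chi(\lambda,t)<\infty\qquad(\lambda<\lambda_c,\ t<\infty).$$
Connections use finitely many sticks. Upper bounds on their probabilities therefore pass to the limits $\lambda\uparrow\lambda_c$ and $t\uparrow\infty$.

**Lemma 3.1.** *For every set $A$, stick $S$ of length at least $1$, and increasing event $E$,*
$$\mathbb P(E,\ A\leftrightarrow S)\lesssim\int_S\mathbb P(E,\ A\leftrightarrow z)\,\mathrm dz.\tag{3.1}$$
*Let $G(z)=\int|S|\,\mathbf 1\{0,z\in S\}\,\nu(\mathrm dS)$, integrated over the lengths present in the model, and let $\mathsf B=\tau\star G\star\tau$. Then*
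$$\mathbb E\big[|\mathscr C(0)|\,\mathbf 1\{0\leftrightarrow x\}\big]\lesssim\chi\,\mathsf B(x).\tag{3.2}$$

*Proof.* Cover $S$ by balls $B(w_i,2)$ centred on its axis, such that the balls $B(w_i,1)\subset S$ have bounded overlap. Each $B(w_i,2)$ is covered by sticks of $\omega$ with probability bounded below. When it is, $A\leftrightarrow B(w_i,2)$ implies $A\leftrightarrow z$ for all $z\in B(w_i,1)$. FKG gives (3.1).

If three distinct points $0,x,y$ lie in one cluster, some stick of $\omega$ has disjoint connections to all three. By Mecke and BK, this has probability $\lesssim\int\mathbb P(0\leftrightarrow S)\mathbb P(x\leftrightarrow S)\mathbb P(y\leftrightarrow S)\,\nu(\mathrm dS)$. Apply (3.1) and integrate over $y$. ∎

In particular, $\mathbb P(x\leftrightarrow S)\lesssim(\tau\star\mathbf 1_S)(x)$ and $\mathbb P(S\leftrightarrow S')\lesssim\int_S\int_{S'}\tau(z-z')\,\mathrm dz\,\mathrm dz'$.

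**Lemma 3.2 (Sprinkling).** *There is $c>0$ such that adding independent sticks with intensity $\mathrm dx\,\mathrm de\,\mu(\mathrm d\ell)$ at most doubles $\chi$ whenever $\chi\int\ell^2\mu(\mathrm d\ell)\le c$. Consequently,*
$$\chi(\lambda,t)\gtrsim(\lambda_c-\lambda+t^{-\alpha})^{-1}\qquad(\lambda\le\lambda_c).\tag{3.3}$$

*Proof.* Split a simple chain of sticks at the new sticks that it uses. By Mecke, BK and (3.1), the new susceptibility is at most $\chi\sum_{n\ge0}(C\chi\int\ell^2\mathrm d\mu)^n$. For (3.3), sprinkle up to the parameters $(\lambda_c+\varepsilon,\infty)$, where $\chi=\infty$, and let $\varepsilon\downarrow0$. ∎

**Lemma 3.3 (Adding abundant sticks).** *Let $\mu$ be a measure of finite mass $N>0$ that is dominated by the intensity of $\omega$.*

1. *Adding $n$ independent sticks with law $\mu/N$ changes the law of $\omega$ by at most $n/\sqrt N$ in total variation.*
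2. *If $N\le\bar N$, then $\int\mathbb P(\omega+S\in E)\,\mu(\mathrm dS)\le\bar N\,(3\mathbb P(E)+e^{-\bar N})$ for every event $E$.*

*Proof.* Write $\omega$ as the sum of a Poisson process of intensity $\mu$, with $Z$ points, and an independent remainder. By Mecke, the integral in (2) equals $\mathbb E[Z\mathbf 1_E]$. Claim (2) follows from $\mathbb E[Z;Z>3\bar N]\le\bar Ne^{-\bar N}$. Claim (1) follows from $\mathbb E|Z/N-1|\le N^{-1/2}$ and the triangle inequality. ∎

### 3.2 Geometric Lemmas

From here until the proof of Proposition 2.2 we assume $d\ge3$ and $\alpha<d/3$. This implies
$$a<d,\qquad\alpha<(d-1)/2.$$

A *$u$-probe* is a stick $S(x,e,u)$ with $x$ uniform in $B_u$ and $e$ uniform, independent of $\omega$. Let $\sigma_u=S(0,e_1,u)$. We measure connectivity at scale $u$ by
$$\bar\tau(u)=\frac1{|B_u|}\int_{B_u}\tau,\qquad p(u)=\mathbb P(0\leftrightarrow\text{$u$-probe}),\qquad q(u)=\mathbb P(\sigma_u\leftrightarrow\text{$u$-probe}).$$
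By invariance under rigid motions, $p(u)=\mathbb E|\mathscr C(\sigma_u)\cap B_u|/|B_u|$.

**Lemma 3.4.** *Let $u\ge8$, let $A\subset B_{u/2}$ be compact, and let $h$ be the probability that a $u$-probe meets $A$. Then $A$ is covered by dyadic cubes of sides $1\le w_i\lesssim u$ with*
$$\sum_iw_i^{d-1}\lesssim h\,u^{d-1}\log u.$$

**Lemma 3.5.** *Let $\rho\ge1$, let $\sigma$ be a stick of length at most $\rho$, and put $v=8(\rho+\operatorname{dist}(0,\sigma))$. Take $x$ uniform in $B_\rho$ and an independent uniform rotation $R$. Then $R(\sigma-x)\subset B_{v/2}$, and $R(\sigma-x)$ meets any fixed ball of radius $r\ge1$ with probability $\lesssim(r/v)^{d-1}$.*

### 3.3 Fourier Lemmas

If $\chi<\infty$, then $\widehat\tau\ge0$. Indeed, $\iint f(x)f(y)\tau(x-y)$ is the expected sum of $(\int_Cf)^2$ over clusters $C$.

**Lemma 3.6.** *Let $f\ge0$ be radial and integrable, and write $u_k=\max\{1,1/|k|\}$. Then for $u,\ell\ge1$,*
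$$|\widehat f(k)|\lesssim\sum_{j\ge0}2^{-j(d-1)/2}\int_{B_{2^ju_k}}f,\tag{3.4}$$
$$\int_{B_u}f\lesssim u^d\int_{|k|\le1/u}|\widehat f|,\qquad\int_{|k|\le1/u}\widehat\tau\lesssim\sup_{v\ge u}\bar\tau(v),\tag{3.5}$$
$$\int|\widehat{\mathbf 1}_{S(0,e,\ell)}(k)|^2\,\mathrm de\lesssim\min\{\ell^2,\ell u_k\}.\tag{3.6}$$

## 4 A Priori Decay

Set $\kappa=(d-a)/8>0$. As a measure on the two endpoints $x,x'$ of the axis, $\nu$ has density $\asymp|x-x'|^{-a-d}$ on $\{|x-x'|\ge1\}$.

**Proposition 4.1.** *At $\lambda_c$ we have $\bar\tau(u)\lesssim u^{-\kappa}$.*

*Proof.* Fix $\lambda<\lambda_c$. For a cube $Q$ of large side $T$, call a cluster $C$ *big in $Q$* if $|C\cap Q|\ge T^{d-\kappa}$. Let $m(T)$ be the expected fraction of $Q$ occupied by such clusters. Since $\theta(\lambda)=0$, we have $m(T)\to0$.

Divide a cube $Q'$ of side $2T$ into $2^d$ cubes of side $T$. Let $\mathcal G$ be the set of points whose cluster is big in their subcube. It involves at most $2^dT^\kappa$ clusters.

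Let $\mu\le\lambda\nu$ have constant density $cT^{-a-d}$ on endpoint pairs in $Q'$ at distance at least $1$. Its mass is $\asymp T^{d-a}=T^{8\kappa}$. Add $\lceil T^{3\kappa}\rceil$ independent sticks drawn from normalised $\mu$. By Lemma 3.3(1), this changes the law by $O(T^{-\kappa})$.

Given $\omega$, each added stick joins two specified big clusters with probability $\gtrsim T^{-2\kappa}$. So $\mathcal G$ ends up in a single cluster, except with probability $O(T^{2\kappa}e^{-cT^\kappa})$. That cluster is big in $Q'$ unless $|\mathcal G|<(2T)^{d-\kappa}$. Therefore
$$m(2T)\ge m(T)-CT^{-\kappa}.$$
Summing over dyadic scales and using $m\to0$ gives $m(T)\lesssim T^{-\kappa}$.

Finally, $\int_Q\int_Q\tau\le|Q|^2(m(T)+T^{-\kappa})$. Take $T=4u$ and let $\lambda\uparrow\lambda_c$. ∎

We next transfer this decay to $q$. For $U\ge8u$, let $\mathcal S_y$ be the set of sticks with length in $[U/4,U/2]$, first endpoint in $B_u$, and second endpoint in $B(y,u)$. This set is empty unless $y\in B_U$. Let $S^-$ and $S^+$ be the substicks of length $u$ at the two ends of $S$.

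**Lemma 4.2.** *For $U\ge8u$,*
$$\int\mathrm dy\int_{\mathcal S_y}\mathbb P(0\leftrightarrow S^-,\ S^+\leftrightarrow y)\,\nu(\mathrm dS)\gtrsim U^{-a}u^{2d}p(u)^2.\tag{4.1}$$
*Moreover, there are $\eta_0,c>0$ such that for large $u$ and $8u\le U\le\min\{t,u^{1+\eta_0}\}$,*
$$p(u)^2\lesssim\bar\tau(U)+e^{-u^c},\qquad p(u)q(u)\lesssim p(U)+e^{-u^c},\qquad q(u)^2\lesssim q(U)+e^{-u^c}.\tag{4.2}$$

*Proof.* Let $X$ be $\{0\}$ or $\sigma_u$. Let $X_y$ be $\{y\}$ or $S(y,e',u)$, where we average over a uniform $e'$. Let $r$ and $r'$ equal $p(u)$ or $q(u)$ according to these two choices.

Apply FKG. Then integrate first over $y$ with $S$ fixed, and afterwards over $S$. This gives
$$\int\mathrm dy\int_{\mathcal S_y}\mathbb P(X\leftrightarrow S^-,\ S^+\leftrightarrow X_y)\,\nu(\mathrm dS)\ge|B_u|^2\,rr'\int_{U/4}^{U/2}\varrho,$$
which contains (4.1).

We have $\lambda\nu(\mathcal S_y)\le\bar N:=Cu^{2d}U^{-a-d}$. Choose $\eta_0$ with $(1+\eta_0)(a+d)<2d$, so that $\bar N\ge u^c$. The event in the display implies $X\leftrightarrow X_y$ in $\omega+S$. Lemma 3.3(2) therefore gives
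$$rr'\lesssim\frac1{|B_U|}\int_{B_U}\mathbb P(X\leftrightarrow X_y)\,\mathrm dy+e^{-u^c}.$$
Extending the sticks $X,X_y$ to length $U$ proves (4.2). ∎

**Proposition 4.3.** *There is $\eta>0$ such that $q(u)\lesssim u^{-\eta}$ at $\lambda_c$.*

*Proof.* We may assume that $u$ is large and $q(u)\ge1/u$. Put $u_j=u^{(1+\eta_0)^j}$, and note that $p(u)\gtrsim u^{-d}$. For each fixed $j$, induction in (4.2) gives
$$q(u_j)\gtrsim q(u)^{2^j},\qquad p(u_j)\gtrsim u^{-d}q(u)^{2^j}.$$
The error terms are negligible because these lower bounds are at least a power of $1/u$. By (4.2) and Proposition 4.1,
$$u^{-2d}q(u)^{2^{j+1}}\lesssim u^{-\kappa(1+\eta_0)^{j+1}}.$$
Fix $j$ with $\kappa(1+\eta_0)^{j+1}\ge2d+1$, and take $\eta=2^{-j-1}$. ∎

## 5 Thinness of Clusters

We first compare an arbitrary stick with a probe.

**Lemma 5.1.** *With $\rho,\sigma,v$ as in Lemma 3.5, we have $\mathbb E|\mathscr C(\sigma)\cap B_\rho|\lesssim\rho^d\,p(v)\log v$.*

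*Proof.* By invariance, the left side divided by $|B_\rho|$ is the probability that $R(\sigma-x)$ meets $A=\mathscr C(0)\cap B_{v/2}$. Condition on $\omega$, cover $A$ using Lemma 3.4, and apply Lemma 3.5 to each cube. The conditional probability is $\lesssim h\log v$, and $\mathbb Eh\le p(v)$. ∎

The next lemma adapts the universal tightness theorem of [Hut21]. Its second hypothesis controls the branches that share one stick.

**Lemma 5.2.** *Fix $c_0>0$. Let $n$ be large, let $t\le n$, let $\Lambda$ be a ball of radius at most $n$, and let $m>0$. Suppose that*
$$\int_\Lambda\int_\Lambda\tau\le\frac{m^2}2,\qquad\mathbb E|\mathscr C(S)\cap\Lambda|\le\frac m2\Big(1+\frac{\operatorname{dist}(S,\Lambda)}n\Big)^{-c_0}\tag{5.1}$$
*for every stick $S$ of length at most $n$. Let $\sigma$ be any such stick. Then, except with probability $O(n^d2^{-\log^2n})$, every cluster of $\omega+\sigma$ has volume at most $m\log^5n$ in $\Lambda$.*

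*Proof.* Let $j=\lceil\log^2n\rceil$. The *mass* of a family of sticks is the volume of its union within $\Lambda$. It is subadditive.

Call $S$ *exceptional* if the event $\{|\mathscr C(S)\cap\Lambda|\ge m\}$ has $j$ disjoint witnesses in $\omega\setminus\{S\}$. By Markov's inequality, BK and Mecke, the probability that some $S\in\omega+\sigma$ is exceptional is at most
$$2^{-j}+2^{-j}\lambda\int_{\ell\le n}\big(1+\operatorname{dist}(S,\Lambda)/n\big)^{-c_0j}\,\nu(\mathrm dS)\lesssim2^{-j}n^d.$$

Suppose that no stick is exceptional and that some finite connected family has mass at least $2j(j+1)m$. Take a rooted spanning tree of this family, with root $\sigma$ if $\sigma$ belongs to it. Choose a stick $S$ whose subtree has mass at least $m$, while the subtree of each child has mass less than $m$.

Collect the children's subtrees into groups of mass in $[m,2m)$, leaving a remainder of mass less than $m$. There are fewer than $j$ groups, since $S$ is not exceptional. Also $|S\cap\Lambda|\le m/2$ by (5.1). So the subtree of $S$ has mass at most $2jm$.

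Remove this subtree and repeat. We obtain $j$ disjoint connected families in $\omega$, each of mass at least $m$. By the first condition in (5.1), one such family exists with probability at most $1/2$. By BK, $j$ disjoint ones exist with probability at most $2^{-j}$. Finally, $2j(j+1)\le\log^5n$ for large $n$. ∎

**Lemma 5.3.** *Let $t$ be large and finite. Suppose that $K\ge1$, and that $\bar\tau(v)\le K^2v^{-2}$ and $p(v)\le K/v$ for all $v\ge1$. For $u\ge4$ and $L=\log(t+u)$,*
$$u\,\bar\tau(u)\lesssim KL^8p(2u)+(t+u)^{-2d},\qquad u\,p(u)\lesssim KL^8q(2u)+(t+u)^{-2d}.\tag{5.2}$$

*Proof.* Put $n=(t+u)^2$ and let $\Lambda$ have radius $\rho\in[1,n]$. We check (5.1) with $m=CK\rho^{d-1}L^2$. The first condition follows from the bound on $\bar\tau$.

For the second, let $S$ have length at most $n$ and distance $D$ from $\Lambda$. Cut it into equal pieces of length at most $\rho$, as few as possible. For dyadic $v$, consider the pieces for which $\rho$ plus the distance to the centre of $\Lambda$ lies in $[v,2v)$. There are $O(\min\{v,n\}/\rho)$ of them. Lemma 5.1 gives
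$$\mathbb E|\mathscr C(S)\cap\Lambda|\lesssim K\rho^{d-1}\sum_{v\ge(\rho+D)/2}\min\{1,n/v\}\log(8v)\lesssim K\rho^{d-1}L^2(1+D/n)^{-1/2}.$$

Let $A$ be $\mathscr C(0)\cap B_u$ or $\mathscr C(\sigma_u)\cap B_u$. By Lemma 5.2 and a union bound, except with probability smaller than any power of $1/n$,
$$|A\cap Q|\lesssim KL^7w^{d-1}$$
for every dyadic cube $Q$ of side $1\le w\lesssim u$. On this event, Lemma 3.4 gives $|A|\lesssim KL^8u^{d-1}h$, where $h$ is the conditional probability that a $2u$-probe meets $A$. Taking expectations proves (5.2). ∎

**Proposition 5.4.** *For large finite $t$, the hypothesis of Lemma 5.3 holds under $\mathbb P_{\lambda_c,t}$ with $K\le\log^Ct$.*

*Proof.* Fix $\lambda<\lambda_c$ and define
$$K=\sup_{u\ge1}\max\{u\sqrt{\bar\tau(u)},\ u\,p(u)\}.$$
This is finite, because $\chi(\lambda,t)<\infty$, $\bar\tau(u)\lesssim\chi u^{-d}$ and $p(u)\lesssim\chi u^{1-d}$. We may assume $K\ge8$. Choose $u$ at which the maximum is at least $K/2$. Then $u\ge K/2$.

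If $u\,p(u)\ge K/2$, then (5.2) gives $q(2u)\gtrsim L^{-8}$. Otherwise $u^2\bar\tau(u)\ge K^2/4$. In that case (5.2) gives first $p(2u)\gtrsim K/(uL^8)$ and then $q(4u)\gtrsim L^{-16}$.

In both cases, Proposition 4.3 and monotonicity give $u^\eta\lesssim\log^{16}(t+u)$. Hence $K\le2u\le\log^Ct$. Now let $\lambda\uparrow\lambda_c$. ∎

## 6 Bounding the Two-Point Function

### 6.1 The Truncated Model

In this subsection $\lambda=\lambda_c$, and a subscript denotes the truncation.

**Proposition 6.1.** *For every $\varepsilon>0$, we have $\bar\tau_t(t)\lesssim t^{\alpha-d+\varepsilon}$.*

*Proof.* Let $s=\limsup_{t\to\infty}\log(t^d\bar\tau_t(t))/\log t$. Proposition 4.1 gives $s\le d-\kappa$. Suppose that $s>\alpha$, and fix a small $\varepsilon\le\kappa/2$. There are arbitrarily large $t$ with
$$\bar\tau_t(t)\ge t^{s-d-\varepsilon},\qquad\bar\tau_v(v)\le v^{s-d+\varepsilon}\quad(v\ge t).$$
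Put $u=2t$. Proposition 5.4 and (5.2) give
$$p_t(u)\ge t^{1+s-d-2\varepsilon}.\tag{6.1}$$

*Step 1: the size of clusters.* For $v\ge t$, monotonicity and (4.2) give
$$p_t(v)^2\le p_{8v}(v)^2\lesssim v^{s-d+\varepsilon}.$$
Together with Lemma 5.1, this verifies (5.1) for balls of radius $n=5u$, with $m=t^{(s+d)/2+\varepsilon}$ and $c_0=\kappa/8$. So for each $y$, except with probability smaller than any power of $1/t$,
$$|\mathscr C(0)\cap B_{5u}|\le M,\qquad|\mathscr C(y)\cap B(y,5u)|\le M,\qquad M:=t^{(s+d)/2+2\varepsilon}.\tag{6.2}$$

*Step 2: adding longer sticks.* Define $U$ by $U^{a+d}=t^2M^2$. Then $U\ge t^{1+c_1}$ with $c_1=(s-\alpha)/(a+d)>0$. Given the configuration truncated at $t$, let
$$W(y)=\lambda_c\,\nu\{S\in\mathcal S_y:\ 0\leftrightarrow S^-,\ S^+\leftrightarrow y\}.$$
The sticks in $\mathcal S_y$ have lengths in $(t,U]$. Therefore $\tau_U(y)\ge\mathbb E[1-e^{-W(y)}]$.

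We claim that $W(y)\lesssim1$ on (6.2). If $0\leftrightarrow S^-$, then $\mathscr C(0)\cup B_1$ has volume $\gtrsim1$ within distance $2$ of $S^-$. The same holds at $y$.

Now fix points $z,z'$, and consider the sticks $S\in\mathcal S_y$ with $z$ within distance $2$ of $S^-$ and $z'$ within distance $2$ of $S^+$. Their direction is determined up to an angle $O(1/U)$. Given the direction, their first endpoint lies in a set of volume $O(u)$ and their length in an interval of size $O(u)$. So their $\nu$-measure is $O(u^2U^{-a-d})$. Integrating over $z,z'$ gives
$$W(y)\lesssim M^2u^2U^{-a-d}\lesssim1.$$

*Step 3: the contradiction.* Always $W(y)\lesssim u^{2d}$, so the complement of (6.2) is negligible. Using $1-e^{-W}\gtrsim W$ on (6.2), and then (4.1) and (6.1), we obtain
$$\bar\tau_U(U)\gtrsim U^{-a-d}u^{2d}p_t(u)^2\gtrsim t^{s-d-8\varepsilon}.$$
On the other hand, $\bar\tau_U(U)\le U^{s-d+\varepsilon}\le t^{s-d+\varepsilon-c_1\kappa/2}$. These bounds are incompatible for large $t$ if $\varepsilon<c_1\kappa/18$. ∎

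### 6.2 Removing the Truncation

**Lemma 6.2.** *For $\lambda<\lambda_c$, $\rho\ge1$ and $t_0\ge2$,*
$$\int_{B_\rho}\tau_\lambda\lesssim\int_{B_\rho}\tau_{\lambda,t_0}+\rho^d\sum_{t,u}t^{-\alpha}\min\{1,u/t\}\int_{\frac1{2u}<|k|\le\frac1u}\widehat\tau_{\lambda,t}(k)^2\,\mathrm dk,\tag{6.3}$$
*where $t\in\{2t_0,4t_0,\dots\}$ and $u\in\{\rho,2\rho,\dots\}$.*

*Proof.* Let $J_t(z)=\nu\{S:\ t/2<\ell\le t,\ 0,z\in S\}$. A connection present at truncation $t$ but not at $t/2$ uses a stick of length in $(t/2,t]$. By Mecke, BK and (3.1),
$$\tau_{\lambda,t}-\tau_{\lambda,t/2}\lesssim\tau_{\lambda,t}\star J_t\star\tau_{\lambda,t}.$$
By (3.6), $\widehat J_t(k)\lesssim t^{-\alpha}\min\{1,u_k/t\}$. Apply (3.5) and sum over $t$. ∎

**Proposition 6.3.** *For every $\varepsilon>0$, we have $\int_{B_\rho}\tau_{\lambda_c}\lesssim\rho^{\alpha+\varepsilon}$.*

*Proof.* Let $s=\limsup_{\rho\to\infty}\log(\int_{B_\rho}\tau_{\lambda_c})/\log\rho\le d-\kappa$, and suppose that $s>\alpha$. Put $c=\min\{1,d-s\}$, and let $\varepsilon$ be small.

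Proposition 6.1 gives $\int_{B_v}\tau_{\lambda,t}\lesssim\max\{v,t\}^{\alpha+\varepsilon}$. Since $\alpha<(d-1)/2$, (3.4) gives
$$\widehat\tau_{\lambda,t}(k)\lesssim\max\{u,t\}^{\alpha+\varepsilon}$$
on the shell indexed by $u$. By (3.5), the integral of $\widehat\tau_{\lambda,t}$ over that shell is $O(u^{s-d+\varepsilon})$. For $u\ge t$ it is also $O(u^{\alpha-d+\varepsilon})$.

For fixed $t\ge\rho$, the sum over $u$ in (6.3) is therefore at most a constant times
$$t^{2\varepsilon}\sum_{\rho\le u\le t}\frac ut\,u^{s-d}+t^{-\alpha}\sum_{u\ge t}u^{2\alpha+2\varepsilon-d}\lesssim t^{3\varepsilon}\rho^{s-d}(\rho/t)^c.$$
Choose $\zeta>0$ with $(1+\zeta)\alpha<s$, and take $t_0=\rho^{1+\zeta}$. Letting $\lambda\uparrow\lambda_c$, we get
$$\int_{B_\rho}\tau_{\lambda_c}\lesssim\rho^{(1+\zeta)(\alpha+\varepsilon)}+\rho^{\,s-c\zeta+3\varepsilon(1+\zeta)}.$$
For small $\varepsilon$, both exponents are less than $s$. This is a contradiction. ∎

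## 7 The Susceptibility

A *submodel* has intensity $\mathrm dx\,\mathrm de\,\mu(\mathrm d\ell)$, where
$$\tfrac12\lambda_c\,\varrho\,\mathbf 1_{[1,2]}\le\mu\le\lambda\,\varrho\,\mathbf 1_{[1,t]}$$
for some $\lambda<\lambda_c$ and $t<\infty$. For a stick $S$ of length $\ell$, let
$$I(\ell)=\iint\mathbb P(x\leftrightarrow S,\ S\leftrightarrow y,\ x\nleftrightarrow y)\,\mathrm dx\,\mathrm dy.$$

**Lemma 7.1.** *There is $\ell_0$ such that $I(\ell)\gtrsim\ell^2\chi^2$ for all $\ell\ge\ell_0$, uniformly over submodels.*

*Proof.* *Step 1: diagrams.* Let $\mathsf T=\mathsf B\star G\star\tau$ and $b=\max\{1-\alpha,0\}$. Proposition 6.3, (3.4) and (3.6) give, for each $\varepsilon>0$,
$$\widehat\tau(k)\lesssim u_k^{\alpha+\varepsilon},\qquad\widehat G(k)\lesssim\int_1^\infty\ell^{-a}\min\{\ell^2,\ell u_k\}\,\mathrm d\ell\lesssim u_k^{b+\varepsilon}.$$
The numbers $2\alpha+b+1$ and $3\alpha+2b$ are both at most $\max\{a,3\alpha\}<d$. Hence $\widehat{\mathsf B}(k)/|k|$ and $\widehat{\mathsf T}(k)$ are dominated on $\{|k|\le1\}$ by a fixed integrable function. Both transforms are uniformly bounded on $\{|k|\ge1\}$.

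Apply Plancherel's theorem. Use (3.6) for $|k|\le1$ and $\int|\widehat{\mathbf 1}_S|^2\lesssim\ell$ for $|k|\ge1$. Uniformly over submodels,
$$\int_S\int_S\mathsf B(z-z')\,\mathrm dz\,\mathrm dz'\lesssim\ell,\qquad\int_S\int_S\mathsf T(z-z')\,\mathrm dz\,\mathrm dz'=o(\ell^2).\tag{7.1}$$
The second estimate uses dominated convergence.

*Step 2: the first moment.* Condition on the sticks of $A=\mathscr C(z)$. The remaining sticks form a Poisson process on the sticks that miss $A$. Removing the sticks that meet $A$ reduces the expected volume of $\mathscr C(z')$ by at most
$$C\chi\int|S'|\,\mathbf 1\{S'\cap A\ne\emptyset\}\,\mathbb P(z'\leftrightarrow S')\,\nu(\mathrm dS'),$$
by Mecke, BK and (3.1). Here $S'$ ranges over the lengths present in the model. Also, (3.1) and (3.2) give
$$\mathbb E\big[|A|\,\mathbf 1\{S'\cap A\ne\emptyset\}\big]\lesssim\chi\,(\mathsf B\star\mathbf 1_{S'})(z).$$
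Multiplying the reduction by $|A|$ and averaging, we find
$$\mathbb E\big[|\mathscr C(z)||\mathscr C(z')|\,\mathbf 1\{z\nleftrightarrow z'\}\big]\ge\chi^2\big(1-C\,\mathsf T(z-z')\big).$$
For a cluster $C$, write $N_C=|C\cap S|$. Integrate over $z,z'\in S$ and use (7.1). For large $\ell$,
$$\mathbb E\sum_{C\ne C'}|C||C'|N_CN_{C'}\gtrsim\ell^2\chi^2.\tag{7.2}$$

*Step 3: the second moment.* By BK, (3.2) and (7.1),
$$\mathbb E\sum_{C\ne C'}|C||C'|N_C^2N_{C'}^2\le\Big(\mathbb E\sum_C|C|N_C^2\Big)^2\lesssim\ell^2\chi^2.\tag{7.3}$$
We have $I(\ell)\ge\mathbb E\sum_{C\ne C'}|C||C'|\,\mathbf 1\{N_CN_{C'}>0\}$. Cauchy–Schwarz with (7.2) and (7.3) completes the proof. ∎

**Proposition 7.2.** *For $\lambda\in[\lambda_c/2,\lambda_c]$ and $t\in[2,\infty]$,*
$$\chi(\lambda,t)\asymp(\lambda_c-\lambda+t^{-\alpha})^{-1}.$$

*Proof.* The lower bound is (3.3). For the upper bound, interpolate linearly between two submodels $\mu\le\mu'$. By the Margulis–Russo formula and translation invariance, the derivative of $\chi$ along this path is $\int I(\ell)\,(\mu'-\mu)(\mathrm d\ell)$. The passage from bounded windows to $\mathbb R^d$ is justified by dominated convergence, using BK and $\chi(\mu')<\infty$.

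Lemma 7.1 now gives
$$\frac1{\chi(\mu)}-\frac1{\chi(\mu')}\gtrsim\int_{\ell\ge\ell_0}\ell^2\,(\mu'-\mu)(\mathrm d\ell).$$
Take $\mu=\lambda\varrho\mathbf 1_{[1,t]}$ and let $\mu'$ increase to $\lambda_c\varrho$. The limit of the right side is $\gtrsim\lambda_c-\lambda+t^{-\alpha}$. The cases $\lambda=\lambda_c$ and $t=\infty$ follow by monotone convergence. ∎

## 8 Proof of Main Theorems

**Proof of Theorem 2.1.** Fix $\lambda\in[\lambda_c/2,\lambda_c)$ and let
$$K=\max\Big\{1,\ \sup_{v\ge1}v^{-\alpha}\int_{B_v}\tau_\lambda\Big\}.$$
Proposition 7.2 shows that $K<\infty$. Together with (3.4), it also gives $\widehat\tau_{\lambda,t}(k)\lesssim\min\{t^\alpha,Ku_k^\alpha\}$.

Choose $\vartheta\in(0,1)$ with $\alpha(1-\vartheta)<1$. Summing over dyadic $t$,
$$\sum_tt^{-\alpha}\min\{1,u/t\}\min\{t^\alpha,Ku^\alpha\}^2\le\sum_{t\le u}t^\alpha+K^\vartheta u^{\alpha\vartheta}\sum_{t>u}\frac ut\,t^{\alpha(1-\vartheta)}\lesssim K^\vartheta u^\alpha.$$
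Insert this in (6.3) with $t_0=2\rho$. The result is $\int_{B_\rho}\tau_\lambda\lesssim K^\vartheta\rho^\alpha$. Thus $K\lesssim K^\vartheta$, and so $K\lesssim1$. Letting $\lambda\uparrow\lambda_c$ proves the first bound of the theorem, and (3.4) gives the second.

For $\lambda<\lambda_c$ we have $\triangle_\lambda\lesssim\int\widehat\tau_\lambda^3$. The integral over $|k|\le1$ is uniformly bounded because $3\alpha<d$. On $|k|\ge1$, use $\widehat\tau_\lambda\lesssim1$ and $\int\widehat\tau_\lambda\le(2\pi)^d$, the latter because $\widehat\tau_\lambda\ge0$ and $\tau_\lambda\le1$. Monotone convergence gives $\triangle_{\lambda_c}<\infty$. ∎

**Proof of Theorem 2.3.** The estimate for $\chi$ is Proposition 7.2. It suffices to prove the other bounds for large $n$ and for $\lambda$ near $\lambda_c$.

*Upper bounds by truncation.* Suppose that $0\le\lambda-\lambda_c\le ct^{-\alpha}$ with $c$ small. Proposition 7.2 and Lemma 3.2 give $\chi(\lambda,t)\lesssim t^\alpha$.

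If $|\mathscr C(0)|\ge n$, then either the truncated cluster has volume at least $n$, or it meets a stick longer than $t$. By (3.1), the second event has probability $\lesssim\chi(\lambda,t)\,t^{1-a}$. Hence
$$\mathbb P_\lambda(|\mathscr C(0)|\ge n)\lesssim t^\alpha/n+1/t.$$
Taking $t=n^{1/(a-1)}$ at $\lambda_c$ gives the bound $n^{-1/(a-1)}$. In particular, $\theta(\lambda_c)=0$. Letting $n\to\infty$ with $t\asymp(\lambda-\lambda_c)^{-1/\alpha}$ gives $\theta(\lambda)\lesssim(\lambda-\lambda_c)^{1/\alpha}$. These are the required upper bounds for $a<3$.

*Upper bounds by entropy.* Let $N$ be the number of closed unit lattice cubes meeting $\mathscr C(0)$. Then $|\mathscr C(0)|\le N\lesssim1+|\mathscr C(0)|$.

Explore the cluster as follows. At each step, choose an unprocessed cube that meets the known part of $\mathscr C(0)$, and reveal all sticks meeting that cube. Stop after $n$ steps, or earlier if no such cube remains. This determines the event $\{N\ge n\}$ in at most $N$ steps.

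Each step reveals the process on a new set of $\nu$-measure $O(1)$. Compare the laws of the exploration at intensities $\lambda_\pm=\lambda_c\pm\varepsilon$. By the chain rule, the relative entropy of the law at $\lambda_-$ with respect to that at $\lambda_+$ is
$$H\lesssim\varepsilon^2\,\mathbb E_{\lambda_-}N\lesssim\varepsilon.$$
The squared Hellinger distance is at most $H$, so
$$\mathbb P_{\lambda_+}(N\ge n)\le2\,\mathbb P_{\lambda_-}(N\ge n)+2H\lesssim\frac1{\varepsilon n}+\varepsilon.$$
Taking $\varepsilon=n^{-1/2}$ bounds the critical tail by $Cn^{-1/2}$. Letting $n\to\infty$ gives $\theta(\lambda_c+\varepsilon)\lesssim\varepsilon$. These are the required upper bounds for $a>3$.

*The lower bound.* Choose
$$(\lambda,t)=(\lambda_c-n^{-1/2},\infty)\ \text{ if }a>3,\qquad(\lambda,t)=(\lambda_c,n^{1/(a-1)})\ \text{ if }a<3.$$
In both cases, Proposition 7.2 and (3.2) give
$$\chi\asymp n^{1-1/\delta},\qquad\mathbb E_{\lambda,t}|\mathscr C(0)|^2\lesssim\chi^3\int_1^t\ell^3\varrho(\ell)\,\mathrm d\ell\lesssim n\chi.$$
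Split $\chi=\int_0^\infty\mathbb P_{\lambda,t}(|\mathscr C(0)|>r)\,\mathrm dr$ at $r=\varepsilon n$ and $r=n/\varepsilon$. Use the critical upper bound on the first range and the second moment on the last. This gives
$$\chi\le C\varepsilon^{1-1/\delta}\chi+\frac n\varepsilon\,\mathbb P_{\lambda_c}(|\mathscr C(0)|\ge\varepsilon n)+C\varepsilon\chi.$$
For a small fixed $\varepsilon$, we conclude that $\mathbb P_{\lambda_c}(|\mathscr C(0)|\ge\varepsilon n)\gtrsim n^{-1/\delta}$. ∎

**Proof of Proposition 2.2.** Here $d\ge2$ and $a>2$ are arbitrary, and we use only Section 3.1. Let
$$\phi(r)=\int|S|\,\mathbf 1\{S\not\subset B_r\}\,\mathbb P_{\lambda_c}(0\leftrightarrow S\text{ using only sticks contained in }B_r)\,\nu(\mathrm dS).$$
Split a chain from $0$ at its first stick not contained in $B_r$. For $\lambda<\lambda_c$ and $t<\infty$, Mecke and BK give
$$\chi(\lambda,t)\le|B_r|+C\phi(r)\chi(\lambda,t).$$
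These susceptibilities are finite, and they are unbounded by (3.3). Hence $\phi(r)\gtrsim1$ for every $r\ge1$.

The covering argument for (3.1), applied to $S\cap B_r$, gives
$$\phi(r)\lesssim\int_{B_{r+3}}\tau_{\lambda_c}(z)\,\big(1+(r-|z|)_+\big)^{-\alpha}\,\mathrm dz.$$
Indeed, a stick that contains $z$ and leaves $B_r$ has length at least $r-|z|-2$. Integrating over $r\in[u,2u]$ yields
$$u\lesssim u^{(1-\alpha)_+}\int_{B_{2u+3}}\tau_{\lambda_c}.$$
This is the first claim for large $u$. For bounded $u$ it holds because $\tau_{\lambda_c}$ is bounded below near the origin.

Now suppose that $\triangle_{\lambda_c}<\infty$. Then the functions $\widehat\tau_{\lambda,t}\ge0$ are bounded in $L^3$. Let $g\in L^3$ be a weak limit as $\lambda\uparrow\lambda_c$ and $t\uparrow\infty$. Then
$$\int e^{-|x|^2/u^2}\tau_{\lambda_c}(x)\,\mathrm dx=c\,u^d\int e^{-u^2|k|^2/4}g(k)\,\mathrm dk=o(u^{d/3}).$$
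The last step follows from Hölder's inequality, after writing $g$ as a bounded function plus one of small $L^3$ norm. For $a>3$ the left side is $\gtrsim u$, which forces $d>3$. ∎

## Appendix A: Proofs of the Geometric and Fourier Lemmas

**Proof of Lemma 3.4.** Choose a maximal set $E\subset A$ such that every dyadic cube of side $w\ge1$ contains at most $w^{d-1}$ of its points. Then $\#E\lesssim u^{d-1}$.

By maximality, each point of $A$ lies in a cube for which equality holds. The maximal cubes of this kind are disjoint and cover $A$. Their sides satisfy $\sum_iw_i^{d-1}\le\#E$, and in particular $w_i\lesssim u$.

Let $Z$ be the number of points of $E$ in a $u$-probe. A point of $B_{u/2}$ belongs to the probe with probability $\asymp u^{1-d}$. Two points $z,z'$ both belong to it with probability $\lesssim u^{1-d}(1+|z-z'|)^{1-d}$. The defining property of $E$ gives
$$\sum_{z'\in E}(1+|z-z'|)^{1-d}\lesssim\log u.$$
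Thus $h\ge(\mathbb EZ)^2/\mathbb EZ^2\gtrsim\#E\,u^{1-d}/\log u$. ∎

**Proof of Lemma 3.5.** The inclusion is immediate. Let $D=\operatorname{dist}(0,\sigma)$. The stick $R(\sigma-x)$ meets $B(z,r)$ exactly when $\operatorname{dist}(R^{-1}z+x,\sigma)\le r$.

This requires $R^{-1}z$ to lie in a fixed ball of radius $O(\rho+r)$, which has probability $\lesssim((\rho+r)/v)^{d-1}$. That bound is trivial if $\rho+r\ge D/4$. Otherwise a hit forces $|z|\ge D/2$, and the bound follows from the area of a spherical cap.

Given $R$, the point $x$ must lie in a translate of the $r$-neighbourhood of $\sigma$. This has probability $\lesssim\min\{1,r/\rho\}^{d-1}$. Multiply the two bounds. ∎

**Proof of Lemma 3.6.** The spherical average of $e^{ik\cdot x}$ is $O((1+|k||x|)^{-(d-1)/2})$. Summing over dyadic annuli gives (3.4).

For the first part of (3.5), test $f$ against $\varphi(x/u)$. Here $\varphi\ge\mathbf 1_{B_1}$ is a Schwartz function with Fourier transform supported in $B_1$. For the second part, test $\widehat\tau\ge0$ against $e^{-u^2|k|^2}$.

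For (3.6), separate the stick into a cylinder and two caps. This gives
$$|\widehat{\mathbf 1}_S(k)|\lesssim1+\min\{\ell,|k\cdot e|^{-1}\}.$$
Since $d\ge3$, the variable $k\cdot e$ has density $O(1/|k|)$. Squaring and integrating proves (3.6). ∎
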